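\documentclass[a4paper]{amsart}
\usepackage{mathrsfs,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathscr{C}}
\newcommand{\hC}{\widehat{\mathscr{C}}}
\newcommand{\YD}{{}^H_H\mathscr{YD}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\ch}{char}
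\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Hilbert and Noether theorems]{\bf The theorems of Hilbert and Noether
for quantum commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C$ be a braided finite tensor category over an algebraically closed field
$k$, for instance the category of Yetter-Drinfeld modules over a finite
dimensional Hopf algebra. We prove that every finitely generated quantum
commutative algebra over $\C$ is Noetherian and satisfies the Nullstellensatz.
All these algebras are finite over finitely generated algebras of invariants if
and only if $k$ has positive characteristic or $\C$ is semisimple. For symmetric
categories this proves a conjecture of Venkatesh, and shows that finite
symmetric tensor categories in positive characteristic are geometrically
reductive. In characteristic zero, a finitely generated quantum commutative
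algebra whose simple quotients are Galois objects is a finite flat family of
Galois objects.
\end{abstract}

\maketitle

\section*{\bf Introduction}

Let $(H,R)$ be a finite dimensional quasitriangular weak Hopf algebra. An
algebra in the module category ${}_H\mathscr{M}$, or in the Yetter-Drinfeld
category $\YD$, is \emph{quantum commutative} if its product is unchanged by the
braiding. Such algebras govern the symmetries of these categories. Zhang and Zhu
\cite{ZZ} proved that a bi-Galois object over the transmutation ${}_RH$ induces
a braided autoequivalence of $\YD$ exactly when it is quantum commutative. These
autoequivalences measure the Brauer group of $(H,R)$, see \cite{Z04,DN,DZ}, and
\cite{SY2} for the corresponding description of Brauer-Picard groupoids. The
algebras in this theory are finite dimensional and simple, so they play the role
of points. To let them vary, one needs the finitely generated quantum
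commutative algebras, which play the role of varieties. One also needs the three
theorems on which algebraic geometry and invariant theory rest: the basis
theorem, the Nullstellensatz, and Noether's finiteness theorem for invariants.

Noether's theorem \cite{No} says that a finitely generated commutative algebra
is finite over its invariants under a finite group, and that the invariants are
finitely generated. It extends to finite group schemes \cite{DG}. For a finite
dimensional Hopf algebra acting on an algebra that is commutative in the
ordinary sense, it can fail in characteristic zero \cite{Zhu} and it holds in
positive characteristic \cite{Sk}. Quantum commutative algebras were introduced
by Cohen and Westreich \cite{CW}. Their integrality over the invariants was
proved in \cite{CWZ} for \emph{triangular semisimple} Hopf algebras in
characteristic zero or large characteristic, by means of determinants.
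Venkatesh \cite{Ve} conjectured that the basis theorem and the finite generation
of invariants hold in every finite \emph{symmetric} tensor category of positive
characteristic. He proved this in the presence of a fibre functor to the
Verlinde category $\mathrm{Ver}_p$ or to an analogue of super vector spaces in
characteristic two. Coulembier, Etingof and Ostrik \cite{CEO} singled out
geometric reductivity as a key condition on a symmetric category and verified it
for $\mathrm{Ver}_{2^n}$; see also \cite{Co}.

A general braiding provides neither determinants nor a fibre functor.
Nevertheless the three theorems can be settled for every braided finite tensor
category $\C$ over an algebraically closed field $k$. Algebras are taken in the
ind-completion of $\C$, and $A^\inv=\Hom(\one,A)$ denotes the algebra of
invariants. Our first result holds without any restriction (see Proposition
\ref{null} and Theorem \ref{basis}).

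\medskip
\textbf{Theorem 1} \emph{Let $A$ be a finitely generated quantum commutative
algebra. Then every finitely generated $A$-module is Noetherian, every simple
$A$-module has finite length in $\C$, and the intersection of the maximal ideals
of $A$ is nilpotent.}
\medskip

The main result determines exactly when Noether's theorem holds (see Theorem
\ref{noether}, Corollary \ref{GR} and Proposition \ref{fail}). Here $S^n(X)$ is
the object of coinvariants of the braid group in $X^{\ot n}$.

\medskip
\textbf{Theorem 2} \emph{The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\ch k>0$ or $\C$ is semisimple;
\item[(ii)] every finitely generated quantum commutative algebra $A$ is finite
over $A^\inv$;
\item[(iii)] for every such $A$, the $k$-algebra $A^\inv$ is finitely generated;
\item[(iv)] $\C$ is geometrically reductive: for every epimorphism $X\to\one$ in
$\C$, the induced map $S^n(X)\to\one$ splits for some $n>0$.
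\end{enumerate}}
\medskip

For symmetric $\C$, Theorems 1 and 2 prove the conjecture of Venkatesh. They
cover all the categories $\mathrm{Ver}_{p^n}$. For Hopf algebras, they extend
the theorem of \cite{CWZ} from triangular to quasitriangular structures and to
every characteristic. They also show that a finitely generated quantum
commutative Yetter-Drinfeld algebra over any finite dimensional Hopf algebra is
a Noetherian ring with a polynomial identity (Corollary \ref{hopf}).

Although Noether's theorem fails in every non-semisimple category of
characteristic zero, it survives for the algebras that are relevant to the
Brauer group (see Theorem \ref{family} and Corollary \ref{galois}).

\medskip
\textbf{Theorem 3} \emph{Let $\ch k=0$, and let $A$ be a finitely generated
quantum commutative algebra whose simple quotients are all Lagrangian. This is
the case if $\C$ is the category of Yetter-Drinfeld modules over $(H,R)$ and the
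simple quotients are quantum commutative Galois objects over ${}_RH$. Then
$A^\inv$ is finitely generated, $A$ is finite and flat over $A^\inv$, and the
simple quotients of $A$ are its closed fibres.}
\medskip

The proofs start from the fact that $A$-modules are modules over an ordinary
ring $\Lambda$ which satisfies a polynomial identity. Central elements of prime
quotients of $\Lambda$ replace determinants as a source of invariants. The trace
ring then bounds the obstruction to lifting invariants. Several of the tools
have earlier sources. The identity comes from comparing $n!$ with an
exponential, as in Regev's theorem \cite{Re}; Etingof and Penneys \cite{EP} made
this comparison for permutation braids. Polynomial identities were used in Hopf
invariant theory by Eryashkin \cite{Er}, and $p$-th powers are used in
\cite{Zhu,Sk}. We rely on the theorem of Coulembier, Stroi\'nski and Zorman
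\cite{CSZ} on algebras of finite length. Our proofs give no bound on the degrees
of generating invariants, and they do not compute the Brauer groups themselves.

Section 1 fixes the notation and states the results that we quote. In Section 2
we study the ring $\Lambda$ and prove Theorem 1. Section 3 contains Noether's
theorem and its consequences. Section 4 treats families of Galois objects. In
the last section we construct the counterexamples in characteristic zero and
illustrate them with Sweedler's Hopf algebra.

\section{\bf Preliminaries}

Except in Corollary \ref{hopf}, the field $k$ is algebraically closed. We fix a
braided finite tensor category $\C$ over $k$ with unit $\one$ and braiding $c$,
and refer to \cite{EGNO} for the basic notions. Let $\hC$ be the ind-completion
of $\C$. Objects of $\C$ are called \emph{finite}. We also fix a projective
generator $P$ of $\C$. The functor $\Hom(P,-)$ on $\hC$ is exact and faithful,
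and commutes with direct sums and intersections. An object $M$ is finite if and
only if $\Hom(P,M)$ is finite dimensional. Tensoring with a nonzero object is
exact and faithful, and $Y\ot P$ is projective for finite $Y$.

\subsection{Quantum commutative algebras}

\begin{defn}
An associative unital algebra $(A,\mu)$ in $\hC$ is \emph{quantum commutative}
if $\mu\circ c_{A,A}=\mu$. It is \emph{finitely generated} if
$\bigoplus_n X^{\ot n}\to A$ is an epimorphism for some finite subobject
$X\subseteq A$.
\end{defn}

Let $A$ be quantum commutative. Modules are right modules in $\hC$. A module is
\emph{finitely generated} if it is a quotient of $Y\ot A$ with $Y$ finite. For a
module $M$ and subobjects $N\subseteq M$, $Y\subseteq A$, we write $NY$ for the
image of $N\ot Y$ in $M$. We have $XY=YX$ for $X,Y\subseteq A$, so the
submodules of $A$ are its two-sided ideals. The ideal $\ann M$ is the largest
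$Y\subseteq A$ with $MY=0$. A nonzero algebra is \emph{prime} if products of
nonzero ideals are nonzero. An ideal is prime if the quotient by it is prime.

Put $M^\inv=\Hom(\one,M)$. Then $A^\inv=\End_A(A)$ is a commutative $k$-algebra.
Each $z\in A^\inv$ acts on every module by an endomorphism, again denoted by
$z$, and these endomorphisms commute with all module maps.

Suppose that a commutative $k$-algebra $T$ acts on an object $M$. We call $M$
\emph{finite over} $T$ if $\Hom(P,M)$ is a finitely generated $T$-module. The
same then holds for $\Hom(Q,M)$ for every finite projective $Q$. If $T$ is
Noetherian, it holds for all $\Ext^i(\one,M)$ as well, since $\one$ has a
resolution by finite projectives.

A graded quantum commutative algebra $A=\bigoplus_{n\ge0}A_n$ is
\emph{standard} if $A_0=\one$, the object $A_1$ is finite, and $A_{n+1}=A_nA_1$
for all $n$. We put $A_+=\bigoplus_{n>0}A_n$. For finite $X$, let
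$S(X)=\bigoplus_n S^n(X)$ be the quotient of the tensor algebra of $X$ by the
ideal generated by the image of $c_{X,X}-\id$. This algebra is standard, and
every morphism from $X$ to a quantum commutative algebra extends to an algebra
map on $S(X)$. Hence every finitely generated quantum commutative algebra is a
quotient of a standard one.

The usual passage to leading terms gives two facts for a standard algebra. It is
prime if products of nonzero graded ideals are nonzero. A nonnegatively graded
module over it is Noetherian if its graded submodules are finitely generated.

\subsection{Weak Hopf algebras}\label{weak}
Let $(H,R)$ be a finite dimensional quasitriangular weak Hopf algebra. Its
finite dimensional modules form a braided finite multitensor category, whose
ind-completion is ${}_H\mathscr{M}$. Write $\one=\bigoplus_i\one_i$ with
$\one_i$ simple. The braiding forces $\one_i\ot X\ot\one_j=0$ for $i\ne j$, so
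the category is a direct sum of braided finite tensor categories. We may take
$P=H$. Then $\Hom(P,A)=A$, and $A^\inv$ is the subalgebra $A^H$ of invariants.

For any finite dimensional weak Hopf algebra $H$, the category $\YD$ is the
module category of the Drinfeld double, which is quasitriangular \cite{NTV}. In
characteristic zero the double is semisimple if $H$ is semisimple \cite{ENO}.

\subsection{Polynomial identities and finite algebras}
We use the following classical facts.

\begin{thm}\label{PI}
Let $\Gamma$ be a finitely generated $k$-algebra with a polynomial identity.
\begin{enumerate}
\item[(i)] Every simple $\Gamma$-module is finite dimensional
\cite[\S13.10]{MR}.
\item[(ii)] The Jacobson radical of $\Gamma$ is nilpotent \cite{Br}.
\item[(iii)] If $\Gamma$ is prime, every nonzero ideal contains a nonzero
central element \cite[\S13.6]{MR}.
\item[(iv)] Let $\Gamma$ be prime with centre $Z$, and let $K$ be the field of
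fractions of $Z$. The trace ring of $\Gamma$ has the form
$T\Gamma\subseteq\Gamma\ot_ZK$, where $T\subseteq K$ is a finitely generated
$k$-algebra. It is a finite $T$-module, it is stable under the automorphisms of
$\Gamma$, and it has a nonzero ideal contained in $\Gamma$ \cite[\S13.9]{MR}.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{CSZ}]\label{CSZ}
An algebra in $\C$ without nonzero nilpotent ideals is exact and is a finite
product of simple algebras. In particular, the finite modules over a simple
quantum commutative algebra $E$ in $\C$ form a finite tensor category $\C_E$
with unit $E$.
\end{thm}

\begin{thm}[{\cite[Thm 4.4.1]{EGNO}}]\label{EO}
If $\ch k=0$, then $\Ext^1(\one,\one)=0$ in every finite tensor category over
$k$.
\end{thm}

\section{\bf The Nullstellensatz and the basis theorem}

In Sections 2--4, $A$ denotes a finitely generated quantum commutative algebra.
The module $P\ot A$ is a compact projective generator of the category of
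$A$-modules. Put
$$\Lambda=\End_A(P\ot A)=\Hom(P,P\ot A).$$
Then $M\mapsto\Hom(P,M)$ is an equivalence from $A$-modules to right
$\Lambda$-modules. The product of $v:P\to M$ and $f:P\to P\ot A$ is the composite
$$P\xrightarrow{\,f\,}P\ot A\xrightarrow{v\ot\id}M\ot A\longrightarrow M.$$
For a subobject $Y\subseteq A$ we write $\Lambda(Y)=\Hom(P,P\ot Y)$. This is an
ideal of $\Lambda$ if $Y$ is an ideal of $A$.

\begin{lem}\label{product}
Let $M$ be a module, and let $N\subseteq M$ and $Y\subseteq A$ be subobjects.
Then $\Hom(P,N)\,\Lambda(Y)=\Hom(P,NY)$. In particular,
$\Lambda(X)\Lambda(Y)=\Lambda(XY)$ for $X,Y\subseteq A$, and $\Lambda$ is a
finitely generated $k$-algebra.
\end{lem}

\begin{proof}
The inclusion $\subseteq$ is clear. Choose maps $v_i:P\to N$ whose images sum to
$N$. They induce an epimorphism $\bigoplus_iP\ot Y\to NY$. Any map $P\to NY$
lifts to a finite part of this sum, so it has the form $\sum v_if_i$ with
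$f_i\in\Lambda(Y)$. The second formula is the case $M=P\ot A$, $N=P\ot X$. If
$X$ is a finite subobject that generates $A$ and contains the unit, then
$\Lambda=\bigcup_n\Lambda(X^n)=\bigcup_n\Lambda(X)^n$, and $\Lambda(X)$ is
finite dimensional.
\end{proof}

\begin{lem}\label{identity}
The algebra $\Lambda$ satisfies a polynomial identity.
\end{lem}

\begin{proof}
The object $U=P^*\ot P$ is a coalgebra with comultiplication
$\id\ot\mathrm{coev}\ot\id$. Duality identifies $\Lambda$ with the convolution
algebra $\Hom(U,A)$. Thus
$$f_1\cdots f_n=\mu_n\circ(f_1\ot\cdots\ot f_n)\circ\Delta_n,$$
where $\mu_n:A^{\ot n}\to A$ and $\Delta_n:U\to U^{\ot n}$ are the iterated
structure maps. For a permutation $\sigma$ choose a braid $b_\sigma$, with the
appropriate underlying permutation, such that
$$b_\sigma\circ(f_{\sigma(1)}\ot\cdots\ot f_{\sigma(n)})
=(f_1\ot\cdots\ot f_n)\circ b_\sigma$$
for all $f_i:U\to A$. This is possible by the naturality of the braiding.
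Quantum commutativity gives $\mu_n\circ b_\sigma=\mu_n$. Therefore
$$f_{\sigma(1)}\cdots f_{\sigma(n)}
=\mu_n\circ(f_1\ot\cdots\ot f_n)\circ b_\sigma\circ\Delta_n.$$

The length of $U^{\ot n}$ is at most $\FPdim(U)^n$, so
$\dim\Hom(U,U^{\ot n})\le\FPdim(U)^{n+1}$. For large $n$ this is less than $n!$.
Then there is a nontrivial relation $\sum_\sigma a_\sigma b_\sigma\Delta_n=0$
with $a_\sigma\in k$, and
$\sum_\sigma a_\sigma x_{\sigma(1)}\cdots x_{\sigma(n)}$ is an identity of
$\Lambda$.
\end{proof}

We can now prove the Nullstellensatz.

\begin{prop}\label{null}
Every simple $A$-module is finite, and its annihilator is a maximal ideal. The
intersection of the maximal ideals of $A$ is nilpotent.
\end{prop}

\begin{proof}
Let $M$ be a simple module. It is finite by Lemmas \ref{product} and
\ref{identity} and Theorem \ref{PI}(i). The object $A/\ann M$ embeds in the
tensor product of $M$ with a dual of $M$, so it is finite too. For every ideal
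$I$ the submodule $MI$ is $0$ or $M$. Hence $A/\ann M$ is prime, and by Theorem
\ref{CSZ} it is simple.

Let $J$ be the intersection of the maximal ideals. We have shown that $J$ kills
every simple module. By Lemma \ref{product}, $\Lambda(J)$ lies in the Jacobson
radical of $\Lambda$. Theorem \ref{PI}(ii) gives
$\Lambda(J^n)=\Lambda(J)^n=0$ for some $n$, and so $J^n=0$.
\end{proof}

The next proposition is our source of invariants.

\begin{prop}\label{prime}
Assume that $A$ is prime.
\begin{enumerate}
\item[(i)] Every nonzero invariant acts injectively on $A$, and every nonzero
ideal $I$ has $I^\inv\neq0$.
\item[(ii)] There are a nonzero ideal $\fc$ and a finitely generated commutative
$k$-algebra $T$, acting on $\fc$ by module endomorphisms, such that $\fc$ is
finite over $T$. For each $t\in T$ there are $a,b\in A^\inv$ with $b\ne0$ and
$bt=a$ on $\fc$. If $A$ is standard, $\fc$ can be chosen graded.
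\end{enumerate}
\end{prop}

\begin{proof}
Let $V=\Hom(P,A)$, and let $\Gamma$ be the quotient of $\Lambda$ by the
annihilator of $V$. We first show that $\Gamma$ is prime. Let $\fa,\fb$ be
ideals of $\Gamma$ with $\fa\ne0$ and $\fa\fb=0$. Then $V\fa=\Hom(P,I)$ for a
nonzero ideal $I$ of $A$. Let $\Sigma$ be the set of maximal ideals of $A$ that
do not contain $I$, and let $J$ be their intersection. The ideal $IJ$ lies in
every maximal ideal, so it is nilpotent by Proposition \ref{null}. Since $A$ is
prime, $J=0$. For $\fm\in\Sigma$ the map $I\to A/\fm$ is an epimorphism. As
$\fb$ kills $\Hom(P,I)$, it kills $\Hom(P,A/\fm)$. Hence
$$V\fb\subseteq\bigcap_{\fm\in\Sigma}\Hom(P,\fm)=\Hom(P,J)=0,$$
and $\fb=0$. So $\Gamma$ is prime. Its centre $Z$ acts faithfully on $V$ by
$\Lambda$-endomorphisms, which gives an embedding
$Z\subseteq\End_A(A)=A^\inv$.

(i) If $0\ne z\in A^\inv$, the kernel of $z$ on $A$ is an ideal killed by $zA$,
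so it is zero. Let $I$ be a nonzero ideal. Since $V\Lambda(I)=\Hom(P,I)\ne0$,
the image of $\Lambda(I)$ in $\Gamma$ is a nonzero ideal. It contains a nonzero
$z\in Z$ by Theorem \ref{PI}(iii). Then $Vz\subseteq\Hom(P,I)$, which means that
$z\in I^\inv$.

(ii) Take $K$ and $T$ as in Theorem \ref{PI}(iv). Let $\fa\ne0$ be the largest
ideal of $T\Gamma$ contained in $\Gamma$. It is a finite $T$-module. By (i), $V$
embeds in $V\ot_ZK$, and $V\fa$ is a nonzero subspace stable under the commuting
actions of $\Lambda$ and $T$. The $\Lambda$-module $V$ is cyclic, because $A$ is
a quotient of $P\ot A$. So $V\fa$ is a finite $T$-module. Define $\fc$ by
$\Hom(P,\fc)=V\fa$. Every $t\in T$ is a fraction $a/b$ with $a,b\in Z$, which
gives the second assertion.

If $A$ is standard, then $V$ and $\Gamma$ are graded. The ideal $\fa$ is stable
under all automorphisms of $\Gamma$, in particular under the action of
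$k^\times$ defined by the grading. As $k$ is infinite, $\fa$ is graded, and so
is $\fc$.
\end{proof}

Call $A$ \emph{Noetherian} if the module $P\ot A$ is Noetherian. Equivalently,
all finitely generated modules are Noetherian. The following lemma adapts the
fact that graded Noetherian algebras are finitely presented \cite{Le}.

\begin{lem}\label{fp}
Let $A$ be standard, and let $I$ be a graded ideal such that $B=A/I$ is
Noetherian. Then $I$ is finitely generated.
\end{lem}

\begin{proof}
Put $X=A_1$, placed in degree one. The kernel $N$ of the multiplication
$X\ot B\to B$ is a graded submodule of a Noetherian module. So $N_n=N_{n-1}B_1$
for all large $n$. Let $\widetilde N_n\subseteq X\ot A_{n-1}$ be the preimage of
$I_n$ under the epimorphism $X\ot A_{n-1}\to A_n$. Then
$N_n=\widetilde N_n/(X\ot I_{n-1})$, and therefore
$$\widetilde N_n=\widetilde N_{n-1}A_1+X\ot I_{n-1}$$
for large $n$. Applying the multiplication, we get
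$I_n=I_{n-1}A_1+A_1I_{n-1}=I_{n-1}A_1$.
\end{proof}

We arrive at the basis theorem. With Proposition \ref{null} it proves Theorem 1.

\begin{thm}\label{basis}
Every finitely generated quantum commutative algebra is Noetherian.
\end{thm}

\begin{proof}
It suffices to treat a standard algebra $A$. Suppose that $A$ is not Noetherian,
and consider the graded ideals $I$ for which $A/I$ is not Noetherian. The union
of a chain of such ideals is again one. Indeed, otherwise the union would be
finitely generated by Lemma \ref{fp}, and so would be a member of the chain. By
Zorn's lemma we may pass to a quotient and assume that $A/I$ is Noetherian for
every nonzero graded ideal $I$.

Suppose that $IJ=0$ for nonzero graded ideals $I$ and $J$. By Lemma \ref{fp},
$P\ot I$ is a finitely generated $A/J$-module, hence Noetherian. The module
$P\ot(A/I)$ is Noetherian too. Then $P\ot A$ is Noetherian, a contradiction. So
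$A$ is prime. Also $A_+\ne0$, because finite algebras are Noetherian. By
Proposition \ref{prime}(i) there is a nonzero homogeneous invariant $z$ of
positive degree.

Put $M=P\ot A$. Then $M/zM=P\ot(A/zA)$ is Noetherian. We finish as in
\cite[Lemma 8.2]{ATV}. Choose a graded submodule $N\subseteq M$ that is maximal
among those which are not finitely generated. Let $N'\supseteq N$ be its
preimage under $z:M\to M$. Then $N/zN'$ embeds in $M/zM$, so it is finitely
generated. If $N'\ne N$, then $N'$ is finitely generated, and hence so is $N$.
If $N'=N$, then $N/zN$ is finitely generated, and induction on the degree shows
that $N$ is finitely generated. In both cases we have a contradiction.
\end{proof}

\section{\bf Finiteness of invariants}

In this section we prove Noether's theorem. The difficulty is that an invariant
of a quotient $A/I$ need not come from an invariant of $A$. The obstruction is
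the connecting map
$$\delta:(A/I)^\inv\longrightarrow\Ext^1(\one,I).$$
We say that $y\in(A/I)^\inv$ \emph{lifts} if $\delta(y)=0$. In the graded case,
a homogeneous invariant that lifts has a homogeneous lift.

\begin{lem}\label{nil}
Let $\ch k=p>0$, let $I$ be a nilpotent ideal, and let $y\in(A/I)^\inv$. Then
$y^q$ lifts for some power $q$ of $p$.
\end{lem}

\begin{proof}
By induction we may assume that $I^2=0$. Then $I$ is an $A/I$-module, so
$\Ext^1(\one,I)$ is a module over $(A/I)^\inv$. We claim that $\delta$ is a
derivation.

For $x\in(A/I)^\inv$ let $0\to I\to E_x\to\one\to0$ be the pullback along $x$ of
$0\to I\to A\to A/I\to0$. Its class is $\delta(x)$, and it comes with a map
$E_x\to A$. The object $F=(E_x\ot E_y)/(I\ot I)$ is an extension
$$0\longrightarrow(I\ot\one)\oplus(\one\ot I)\longrightarrow F
\longrightarrow\one\longrightarrow0$$
with class $(\delta(x),\delta(y))$. Since $I^2=0$, multiplication induces a map
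$F\to A$. On the quotient $\one$ this map induces $xy$. On $I\ot\one$ it is the
action of $y$. On $\one\ot I$ it is left multiplication by $x$, which is the
action of $x$ by quantum commutativity. The naturality of connecting maps gives
$$\delta(xy)=y\,\delta(x)+x\,\delta(y).$$
Hence $\delta(y^p)=p\,y^{p-1}\delta(y)=0$.
\end{proof}

\begin{lem}\label{torsion}
Let $\ch k=p>0$, let $z\in A^\inv$, and put $I=zA$. Assume that $z$ acts
injectively on $I$. Assume also that, for some $m$, the element $z^m$ kills all
elements of $\Ext^1(\one,I)$ that are killed by a power of $z$. Then every
$y\in(A/I)^\inv$ has a power that lifts.
\end{lem}

\begin{proof}
The ideal $I/z^mI$ of $A/z^mI$ is nilpotent. By Lemma \ref{nil}, some power
$y^q$ lifts to an invariant of $A/z^mI$. So $\delta(y^q)$ lies in the image of
$\Ext^1(\one,z^mI)\to\Ext^1(\one,I)$. Since $z^m:I\to z^mI$ is an isomorphism,
we have $\delta(y^q)=z^m\omega$ for some $\omega\in\Ext^1(\one,I)$.

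The action of $z$ on $I$ factors as $I\hookrightarrow A\xrightarrow{z}I$, and
$\delta(y^q)$ maps to zero in $\Ext^1(\one,A)$. Hence
$z^{m+1}\omega=z\,\delta(y^q)=0$. By hypothesis $z^m\omega=0$, that is,
$\delta(y^q)=0$.
\end{proof}

The trace ring supplies the bound required in Lemma \ref{torsion}.

\begin{lem}\label{bound}
Let $A$ be prime, let $\fc$ be as in Proposition \ref{prime}(ii), and let
$z\in\fc^\inv$. Then a single power of $z$ kills all elements of
$\Ext^1(\one,A)$ that are killed by a power of $z$.
\end{lem}

\begin{proof}
The $T$-module $\Ext^1(\one,\fc)$ is Noetherian, and $z$ acts on it
$T$-linearly. So the kernels of the powers of $z$ on it stabilize, say at $z^m$.
The action of $z$ on $A$ factors as $A\xrightarrow{z}\fc\hookrightarrow A$. Let
$\omega\in\Ext^1(\one,A)$ be killed by a power of $z$. Its image in
$\Ext^1(\one,\fc)$ under the first map is killed by a power of $z$, hence by
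$z^m$. Applying the second map gives $z^{m+1}\omega=0$.
\end{proof}

Combining these lemmas, we obtain the main theorem.

\begin{thm}\label{noether}
Assume that $\ch k>0$ or that $\C$ is semisimple. Let $A$ be a finitely
generated quantum commutative algebra. Then $A^\inv$ is a finitely generated
$k$-algebra, and $A$ is finite over $A^\inv$.
\end{thm}

\begin{proof}
Call a standard algebra $B$ \emph{good} if it has homogeneous invariants
$z_1,\dots,z_r$ of positive degree such that the ideal $\sum z_iB$ contains
$B_n$ for all large $n$. Induction on the degree shows that a good algebra is
finite over $Z_0=k[z_1,\dots,z_r]$. Any quotient $A$ of $B$ is then finite over
$Z_0$ as well. An epimorphism $P\to\one$ embeds $A^\inv$ in $\Hom(P,A)$, so
$A^\inv$ is a finite $Z_0$-module. It therefore suffices to show that every
standard algebra is good.

Suppose that the standard algebra $A$ is not good. By Theorem \ref{basis} we may
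pass to a quotient and assume that $A/I$ is good for every nonzero graded ideal
$I\subseteq A_+$. Clearly $A_+\neq0$. We shall find a nonzero graded ideal
$I\subseteq A_+$ with the following two properties:
\begin{enumerate}
\item[(a)] either $I^2=0$, or $I=zA$ for a homogeneous invariant $z$;
\item[(b)] every invariant of $A/I$ has a power that lifts.
\end{enumerate}
If $\C$ is semisimple, (b) is automatic.

If $A$ has a nonzero graded ideal with square zero, take this ideal as $I$.
Property (b) follows from Lemma \ref{nil}.

Assume now that there is no such ideal. Among the nonzero graded ideals
contained in $A_+$, choose an ideal $J$ whose annihilator $\fp$ is maximal. Then
$\fp$ is graded, and it is prime. Indeed, suppose that $I_1I_2\subseteq\fp$ for
graded ideals with $I_1\not\subseteq\fp$. Then $JI_1$ is nonzero and is killed
by $\fp+I_2$, so $I_2\subseteq\fp$ by maximality. Since
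$(J\cap\fp)^2\subseteq J\fp=0$, we have $J\cap\fp=0$. Thus we may view $J$ as a
nonzero graded ideal of the prime algebra $\bar A=A/\fp$.

Choose a graded ideal $\fc\subseteq\bar A$ as in Proposition \ref{prime}(ii).
The graded ideal $J\cap\fc$ of $\bar A$ is nonzero. By Proposition
\ref{prime}(i) it contains a nonzero homogeneous invariant $z$. As $z\in J^\inv$,
it is also an invariant of $A$, of positive degree. Put $I=zA$. The element $z$
kills $\fp$ and acts injectively on $\bar A$. So the kernel of $z:A\to A$ is
$\fp$, and $I\cong\bar A$ as $A$-modules. By Lemma \ref{bound}, applied to
$\bar A$, the hypotheses of Lemma \ref{torsion} on $I$ are satisfied. This gives
(b) in positive characteristic.

Now $A/I$ is good. Let $y_1,\dots,y_r$ be invariants as in the definition. We
may replace them by powers, so by (b) we may assume that they have homogeneous
lifts $z_1,\dots,z_r\in A^\inv$. Then $A_+^N\subseteq I+\sum z_iA$ for some $N$.
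If $I^2=0$, it follows that $A_+^{2N}\subseteq\sum z_iA$. If $I=zA$, then
$A_+^N\subseteq zA+\sum z_iA$. Since $A_+^N=\bigoplus_{n\ge N}A_n$, the algebra
$A$ is good in both cases. This contradiction proves the theorem.
\end{proof}

\begin{cor}\label{GR}
Assume that $\ch k>0$ or that $\C$ is semisimple. Then $\C$ is geometrically
reductive. Moreover, there is an integer $n>0$, depending only on $\C$, such
that $y^n$ lifts for every quantum commutative algebra $B$, every ideal $I$, and
every $y\in(B/I)^\inv$.
\end{cor}

\begin{proof}
An epimorphism $X\to\one$ induces an epimorphism $S(X)\to S(\one)=k[t]$. By
Theorem \ref{noether}, $k[t]$ is finite over the image of $S(X)^\inv$. So this
image contains some $t^n$ with $n>0$, which means that $S^n(X)\to\one$ splits.

Apply this to an epimorphism $\pi:P\to\one$, and let $s:\one\to S^n(P)$ be a
splitting. Given $y$, lift $y\circ\pi$ to a map $P\to B$. The induced algebra
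map $S(P)\to B$ sends $s$ to a lift of $y^n$.
\end{proof}

Thus the invariants parametrize the simple quotients.

\begin{cor}
Under the hypotheses of Theorem \ref{noether}, the map $\fm\mapsto\fm^\inv$ is a
bijection from the maximal ideals of $A$ to the maximal ideals of $A^\inv$.
\end{cor}

\begin{proof}
The module $A/\fm$ is simple and finite, so $(A/\fm)^\inv=k$, and $\fm^\inv$ is
maximal. The $A^\inv$-module $\Hom(P,A)$ is faithful and finitely generated.
Hence $\fn A\ne A$ for every maximal ideal $\fn$ of $A^\inv$, which gives
surjectivity. If $\fm\ne\fm'$, then $A/(\fm\cap\fm')=A/\fm\times A/\fm'$. The
idempotent $(1,0)$ lifts by Corollary \ref{GR}, and its lift lies in $\fm'$ but
not in $\fm$.
\end{proof}

We now translate these results into the language of Hopf algebras.

\begin{cor}\label{hopf}
Let $(H,R)$ be a finite dimensional quasitriangular weak Hopf algebra over an
arbitrary field $k$. Let $A$ be a quantum commutative $H$-module algebra that is
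finitely generated as a $k$-algebra.
\begin{enumerate}
\item[(i)] If $\ch k>0$ or $H$ is semisimple, then $A^H$ is a finitely generated
$k$-algebra and $A$ is a finite $A^H$-module.
\item[(ii)] If $H$ is a Hopf algebra, then $A$ is a left and right Noetherian
ring with a polynomial identity.
\end{enumerate}
The same holds for a quantum commutative algebra in $\YD$, with invariants taken
in $\YD$. In this case $H$ need not be quasitriangular.
\end{cor}

\begin{proof}
Invariants commute with extension of the base field, and all the conclusions
descend along such an extension. So we may assume that $k$ is algebraically
closed. Statement (i) follows from Theorem \ref{noether} and Subsection
\ref{weak}.

For (ii), apply Section 2 to ${}_H\mathscr{M}$ with the reversed tensor product
and with $P=H$. The modules are then the left modules over the smash product
$A\#H$, and $\Lambda=(A\#H)^{op}$. By Lemma \ref{identity} and Theorem
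\ref{basis}, the ring $A\#H$ has a polynomial identity and is left Noetherian.
It contains $A$ and is free as a right $A$-module, so $A$ has both properties.
The same argument for $A^{op}$ over $H^{cop}$ shows that $A$ is right
Noetherian. For the last assertion, replace $H$ by its Drinfeld double.
\end{proof}

\section{\bf Families of quantum commutative Galois objects}

Recall that a module $M$ with action $\rho$ is \emph{local} if
$\rho\circ c_{A,M}\circ c_{M,A}=\rho$. The module $A$ is local, and so are sums
and subquotients of local modules. By Theorem \ref{basis}, the finitely
generated local modules form an abelian category $\mathscr{L}_A$.

\begin{defn}
A simple quantum commutative algebra $E$ in $\C$ is \emph{Lagrangian} if every
simple local $E$-module is isomorphic to $E$.
\end{defn}

We first extend Proposition \ref{prime}(ii) to modules.

\begin{lem}\label{devissage}
Every nonzero finitely generated $A$-module $M$ has a nonzero submodule $N$ that
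is finite over a finitely generated commutative subalgebra of $\End_A(N)$.
\end{lem}

\begin{proof}
Choose a nonzero submodule $M'\subseteq M$ whose annihilator $\fp$ is maximal.
Then all nonzero submodules of $M'$ have annihilator $\fp$. It follows that
$B=A/\fp$ is prime and that nonzero invariants of $B$ act injectively on $M'$.

Take $\fc\subseteq B$ and $T$ as in Proposition \ref{prime}(ii), and put
$N=M'\fc\ne0$. Since $M'$ is a quotient of $Y\ot B$ with $Y$ finite, there is an
epimorphism $\pi:Y\ot\fc\to N$. The algebra $T$ acts on $Y\ot\fc$, and this
object is finite over $T$ because
$\Hom(P,Y\ot\fc)=\Hom(Y^*\ot P,\fc)$. Let $t\in T$, and write $bt=a$ with
$a,b\in B^\inv$ and $b\ne0$. Then $b\circ\pi\circ t=a\circ\pi$ vanishes on
$\ker\pi$. Since $b$ is injective on $N$, the kernel of $\pi$ is stable under
$t$. So $T$ acts on $N$, and $N$ is finite over $T$.
\end{proof}

\begin{lem}\label{vanish}
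Let $\ch k=0$, and assume that all simple quotients of $A$ are Lagrangian. Then
$\Ext^1(\one,M)=0$ for every $M\in\mathscr{L}_A$.
\end{lem}

\begin{proof}
Let $M$ be simple. By Proposition \ref{null}, it is a simple local module over
the simple quotient $E=A/\ann M$. So $M\cong E$. The free module functor
$\C\to\C_E$ is exact and preserves projectives. Hence
$$\Ext^1_{\C}(\one,E)=\Ext^1_{\C_E}(E,E)=0$$
by Theorems \ref{CSZ} and \ref{EO}. The lemma follows for all finite local
modules.

Next let $N\in\mathscr{L}_A$ be finite over a finitely generated commutative
subalgebra $T\subseteq\End_A(N)$. Let $P_\bullet\to\one$ be a resolution by
finite projectives. Then $\Hom(P_\bullet,N)$ is a complex of finite $T$-modules.
For a maximal ideal $\ft$ of $T$, its reduction modulo $\ft^n$ is
$\Hom(P_\bullet,N/\ft^nN)$. So the $\ft$-adic completion of $\Ext^1(\one,N)$ is
$\varprojlim_n\Ext^1(\one,N/\ft^nN)$. This limit is zero, since the modules
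$N/\ft^nN$ are finite and local. As $\ft$ was arbitrary, $\Ext^1(\one,N)=0$.

Finally, by Lemma \ref{devissage} and Theorem \ref{basis}, every
$M\in\mathscr{L}_A$ has a finite filtration whose quotients are of the type just
considered.
\end{proof}

\begin{thm}\label{family}
Let $\ch k=0$, and let $A$ be a finitely generated quantum commutative algebra
whose simple quotients are all Lagrangian. Put $Z=A^\inv$.
\begin{enumerate}
\item[(i)] The functor $M\mapsto M^\inv$ is an equivalence from $\mathscr{L}_A$
to the category of finitely generated $Z$-modules.
\item[(ii)] The $k$-algebra $Z$ is finitely generated, and $\Hom(P,A)$ is a
finitely generated flat $Z$-module.
\item[(iii)] The simple quotients of $A$ are exactly the algebras $A/\fn A$,
where $\fn$ runs over the maximal ideals of $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{vanish}, the functor $M\mapsto M^\inv=\Hom_A(A,M)$ is exact on
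$\mathscr{L}_A$. Let $M\in\mathscr{L}_A$, and let $M'$ be the submodule generated
by $M^\inv$. If $M'\ne M$, then $M/M'$ has a simple quotient, which is
isomorphic to a simple quotient $E$ of $A$. By exactness the unit of $E$ lifts
to $M^\inv$. This is impossible, because $M^\inv$ maps to zero in $E$. So $A$ is
a projective generator of $\mathscr{L}_A$, with endomorphism ring $Z$.

For a finitely generated ideal $\fa$ of $Z$, exactness gives
$(\fa A)^\inv=\fa$. Since $A$ is Noetherian, so is $Z$. Statement (i) now
follows from Morita theory, with quasi-inverse $A\ot_Z-$. This functor is exact,
so $\Hom(P,A)$ is flat over $Z$. It matches the simple quotients of $Z$ with
those of $A$, which proves (iii).

It remains to prove the two finiteness statements. By Lemma \ref{devissage}, $A$
has a finite filtration with quotients $N\in\mathscr{L}_A$ such that $\Hom(P,N)$
is a finitely generated module over $\End_A(N)$. By (i),
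$\End_A(N)=\End_Z(N^\inv)$ is a finite $Z$-module. So each $N$ is finite over
$Z$, and hence $A$ is finite over $Z$. Then the finitely generated $k$-algebra
$\Lambda=\Hom(P^*\ot P,A)$ is a finite module over its central subalgebra $Z$.
By the Artin-Tate lemma \cite[\S13.9]{MR}, $Z$ is finitely generated.
\end{proof}

\begin{cor}\label{galois}
Let $\ch k=0$, and let $(H,R)$ be a finite dimensional quasitriangular weak Hopf
algebra whose unit module is simple. Let $A$ be a finitely generated quantum
commutative algebra in $\YD$. Assume that every simple quotient of $A$ is a
quantum commutative Galois object over ${}_RH$ in the sense of \cite{ZZ}. Then
$A$ is a finite flat family over the affine scheme $\Spec A^\inv$ of finite
type, and its closed fibres are these Galois objects.
\end{cor}

\begin{proof}
By \cite[Thm 2.5]{ZZ}, the algebra ${}_RH$ is the image of the unit under the
right adjoint of the forgetful functor $\YD\to{}_H\mathscr{M}$. This is the
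canonical Lagrangian algebra of the Drinfeld center, see \cite{SY1,SY2}. If $E$
is a quantum commutative Galois object, then $E\,\Box-$ is a braided
autoequivalence by \cite[Thm 3.6]{ZZ}, and it sends ${}_RH$ to $E$. So $E$ is
Lagrangian, and Theorem \ref{family} applies.
\end{proof}

\section{\bf Square-zero extensions}

In this section we complete the proof of Theorem 2 by constructing
counterexamples in every non-semisimple category of characteristic zero.

\begin{prop}\label{fail}
Assume that $\ch k=0$ and that $\C$ is not semisimple. Then conditions
\emph{(ii)}, \emph{(iii)} and \emph{(iv)} of Theorem 2 all fail.
\end{prop}

\begin{proof}
The unit is not projective, since otherwise every object would be projective.
So there is an extension $0\to L\to X\to\one\to0$ with $L$ simple and with class
$\xi\ne0$. By Theorem \ref{EO}, $L\not\cong\one$.

Let $F^j_n\subseteq X^{\ot n}$ be the sum of the tensor products in which $j$
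factors are equal to $L$. Then $B=\bigoplus_nX^{\ot n}/F^2_n$ is a quotient of
the tensor algebra. The object $B_n$ is an extension of $\one$ by
$F^1_n/F^2_n=L^{\oplus n}$, with class $(\xi,\dots,\xi)$. Multiplication by
$B_m$, on either side, acts on $L^{\oplus n}$ through $B_m\to\one$ and a
coordinate inclusion $L^{\oplus n}\to L^{\oplus(n+m)}$. So the kernels of the
sum maps $L^{\oplus n}\to L$ form an ideal of $B$. Let $A$ be the quotient by
this ideal. It is generated by $A_1=X$, and for $n>0$ we have extensions
$$0\longrightarrow L\longrightarrow A_n\longrightarrow\one\longrightarrow0$$
with class $n\xi$.

The braiding $c_{X,X}$ preserves $F^1_2$ and $F^2_2$. It exchanges the two
summands of $F^1_2/F^2_2$ and induces the identity on the quotient $\one$. Hence
$\mu\circ c_{X,X}-\mu:X\ot X\to A_2$ factors through a map $\one\to L$, which is
zero. So $A$ is a quotient of $S(X)$, and in particular it is quantum
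commutative.

Since $n\xi\ne0$ and $\Hom(\one,L)=0$, we have $A_n^\inv=0$ for $n>0$. Thus
$A^\inv=k$, while $A$ is not finite. So (ii) fails. The map $S^n(X)\to\one$
factors through $A_n$ and therefore never splits. So (iv) fails.

Finally, let $I\subseteq A$ be the sum of the subobjects $L\subseteq A_n$, so
that $A/I=k[t]$. Let $A'$ be the quotient of $A\ot k[\epsilon]/(\epsilon^2)$ by
the ideal $\epsilon I$. It is finitely generated and quantum commutative. Its
invariants form the algebra $k\oplus\epsilon k[t]$ with $\epsilon^2=0$, which is
not finitely generated. So (iii) fails.
\end{proof}

Theorem 2 now follows from Theorem \ref{noether}, Corollary \ref{GR} and
Proposition \ref{fail}.

\begin{eg}
Let $\ch k\ne2$, and let $H_4$ be Sweedler's Hopf algebra. It has a grouplike
generator $g$ of order two and a generator $h$ with $h^2=0$, $gh=-hg$ and
$\Delta(h)=1\ot h+h\ot g$. Give it the triangular structure
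$$R_0=\tfrac12(1\ot1+1\ot g+g\ot1-g\ot g).$$
Take for $L$ the sign module. The algebra of Proposition \ref{fail} is then
$A=k[t,u]/(u^2)$, with
$$g\cdot t=t,\qquad g\cdot u=-u,\qquad h\cdot t=u,\qquad h\cdot u=0.$$
We have $h\cdot t^n=n\,t^{n-1}u$. In characteristic zero $A^{H_4}=k$, and we
recover the counterexample of \cite{Zhu}. In characteristic $p$ the same
formulas define a quantum commutative algebra with $A^{H_4}=k[t^p]$. It is free
of rank $2p$ over its invariants. This shows that the powers in Lemma \ref{nil}
and Corollary \ref{GR} are necessary.
\end{eg}

\end{document}
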